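\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\OP}{\operatorname{OP}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ls}{\lesssim}

\begin{document}
\title[The Sharp Weyl Remainder]{The Sharp Weyl Remainder for\\ Lipschitz Domains and H\"older Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

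\begin{abstract}
Weyl's law is shown to hold with remainder $O(\lambda^{n-1})$ for second order elliptic operators in divergence form on every bounded Lipschitz domain in $\R^n$, $n\ge2$, under Dirichlet, Neumann or mixed conditions. This removes the logarithm from Courant's estimate. The coefficients may be Lipschitz continuous, or even H\"older continuous with an exponent slightly below~$1$. The main tool is a dyadic decomposition of the symbol, in which each term is split along a resonance set in the way type $1,1$-symbols are split along the twisted diagonal. It shows that momentum is conserved in the quadratic mean. Eigenvalues are then counted by a sum rule, and the boundary is treated by counting chords.
\end{abstract}
\maketitle

\section{Introduction}
The remainder in Weyl's law has been studied since 1920, when Courant \cite{Co} obtained the bound $O(\lambda^{n-1}\log\lambda)$ by bracketing. The optimal order $O(\lambda^{n-1})$ was reached for closed manifolds by Avakumovi\'c \cite{Av} and H\"ormander \cite{H68}, and for smooth boundaries by Seeley \cite{Se78,Se80}.

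Much effort has since gone into lowering the smoothness required for this order. After work of Zielinski \cite{Zi99} and Ivrii \cite{Iv00}, it was obtained by Bronstein and Ivrii \cite{BI} when the first derivatives of the coefficients have a logarithmic modulus of continuity. Ivrii \cite{Iv03} included boundaries somewhat better than $C^1$.

Two borderline cases have, to the author's knowledge, remained open. One is that of Lipschitz \emph{domains}. Here Courant's logarithm persists even for the Laplacian, cf.\ Netrusov and Safarov \cite{NS}, although Frank and Larson \cite{FL} obtained two-term asymptotics for all Riesz means of positive order. The other is that of Lipschitz \emph{coefficients}. For these, Smith's cluster estimates \cite{Sm} bound the number of eigenvalues in a unit window, but do not give the asymptotics. For coefficients in $C^\alpha$, $\alpha\le1$, the known remainders are of order $\lambda^{n-\alpha}$, up to small losses; cf.\ \cite{Zi98,BI}.

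The present paper settles both cases simultaneously, and shows moreover that the coefficients need not be differentiable anywhere.

\subsection{Background}
Let $\Omega\subset\R^n$ be a bounded Lipschitz domain, i.e.\ locally the region above a Lipschitz graph. Let $a(x)$ be a real symmetric matrix with $c_0\le a(x)\le c_0^{-1}$ on $\overline\Omega$. For a closed subspace $H^1_0(\Omega)\subset\mathcal V\subset H^1(\Omega)$, the form $\int_\Omega a\nabla u\cdot\nabla\bar u\,dx$ on $\mathcal V$ defines a self-adjoint operator $P_\Omega$ in $L_2(\Omega)$. The number of its eigenvalues in $[0,\lambda^2]$ is denoted by $N(\lambda)$, and $c_n=(2\pi)^{-n}|B(0,1)|$.

The usual way to treat $a\in C^\alpha$ is to mollify it at a scale $\varepsilon$, which changes $N(\lambda)$ by about $\varepsilon^\alpha\lambda^n$. The pseudo-differential calculus requires $\varepsilon\gg1/\lambda$. But the sharp remainder requires $\varepsilon\approx1/\lambda$ when $\alpha=1$, which leads to symbols of type $1,1$. For $\alpha<1$ it requires $\varepsilon$ to be smaller than the wavelength.

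\subsection{Outline of Results}
Throughout $n\ge2$, and $\alpha_n=1-\frac1{240(2n+7)}$.

\begin{thm}\label{main}
If $\Omega$ is a bounded Lipschitz domain and $a\in C^{0,\alpha}(\overline\Omega)$ with $\alpha_n<\alpha\le1$, then
\begin{equation}\label{weyl}
N(\lambda)=c_n\lambda^n\int_\Omega(\det a)^{-1/2}\,dx+O(\lambda^{n-1})\quad\text{for }\lambda\to\infty.
\end{equation}
\end{thm}

\begin{cor}\label{mfd}
Let a compact smooth $n$-manifold, with or without boundary, carry a Riemannian metric of class $C^{0,\alpha}$, $\alpha>\alpha_n$. Then the Dirichlet and Neumann Laplacians fulfil $N(\lambda)=c_n\lambda^n\operatorname{Vol}+O(\lambda^{n-1})$.
\end{cor}

The order in \eqref{weyl} cannot be improved, as a cube shows. The number $\alpha_n$ is not claimed to be optimal, but some restriction on $\alpha$ is necessary; cf.\ Example~\ref{ex}.

The central step has a parallel in Johnsen's analysis of type $1,1$-operators \cite{J}. There a symbol is frequency modulated in $x$ and decomposed dyadically. The $k$th term is then split at the distance $\varepsilon=2^{-k\theta}$ from the twisted diagonal, using H\"ormander's localisation \cite{H89}; cf.\ \cite[Sect.~6.2]{J}. The near part is handled by a pointwise estimate involving a quadratic mean over the frequency variable, and the far part by its spectral support.

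Here a similar scheme is applied to the commutator $[P,D]$, where $P=-\dv a\nabla$ and $D=-i\nabla$. The twisted diagonal is replaced by the \emph{resonance set}
\[
\{\,(k,\xi)\mid p(x,\xi+k)=p(x,\xi)\,\},\qquad p(x,\xi)=a(x)\xi\cdot\xi .
\]
For $n\ge2$ the near part is small in the quadratic mean over the energy surface, whilst the far part is almost a commutator with $P$.

Several other known ideas enter. The gain just mentioned is a form of velocity averaging \cite{GLPS}. Eigenvalues are counted by a trace identity of the kind introduced by Harrell and Stubbe \cite{HS}. At the boundary, Seeley's device of choosing the direction of time is combined with Pleijel's Tauberian argument \cite{Pl} and Crofton's principle that the measure of the set of chords is bounded by the surface area.

\subsection*{Contents}
Section~\ref{prel} introduces the periodic setting. Section~\ref{dos} bounds the density of states under a hypothesis on $[P,D]$, which is verified by induction on scales in Section~\ref{dyad}. The periodic Weyl law follows in Section~\ref{sum}, and Theorem~\ref{main} in Section~\ref{bdry}. Section~\ref{final} contains Corollary~\ref{mfd} and a counterexample. Two elementary lemmas are placed in appendices.

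\section{Preliminaries on Periodic Operators}\label{prel}
\subsection{Frequency Modulation and Scaling}
One may assume $\alpha<1$ and, by the min-max principle, that $\mathcal V$ is $H^1_0$ or $H^1$. Put $h=1/\lambda$, which is assumed small.

Extend $a$ to an elliptic $C^\alpha$-matrix which is periodic with respect to a cubic lattice, with $\overline\Omega$ inside one cell. Mollification at the scale $h^{1/\alpha}$ gives $\tilde a\in C^\infty$ with
\[
(1-Ch)\tilde a\le a\le(1+Ch)\tilde a,\qquad |\nabla\tilde a|\le Ch^{1-1/\alpha}.
\]
By min-max it suffices to treat $(1\pm Ch)\tilde a$, for which the integral in \eqref{weyl} is changed by $O(h)$.

Space is now dilated by the factor $1/h$, keeping the notation $a$, $\Omega$. The task becomes to count the eigenvalues $\le1$ with an error $O(h^{1-n})$. After adjusting $c_0$, the matrix $a$ is smooth, periodic and fulfils
\begin{equation}\label{hyp}
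c_0\le a\le c_0^{-1},\qquad |a(x)-a(y)|\le C_0(h|x-y|)^\alpha,\qquad |\nabla a|\le C_0\delta,\quad \delta:=h^{9/10}.
\end{equation}
Sections~\ref{dos}--\ref{sum} use only \eqref{hyp}. Constants implied by $\ls$ are independent of $h$, of the period and of the higher derivatives of $a$. With
\[
\omega(r)=(hr)^{3/4}
\]
one has $|a(x)-a(y)|\ls\omega(|x-y|)$, and $\delta\le\omega(r)$ for $r\ge1$.

For $P=D\cdot aD$ on $L_2(\R^n)$ and $\eta>0$ put
\[
H=P-1,\qquad R_\eta=(H-i\eta)^{-1},\qquad \Pi_\eta=1_{[-\eta,\eta]}(H).
\]
Since $\nabla a$ is bounded, $\|u\|_{H^2}\ls\|Hu\|+\|u\|$. Multiplication by a function $f$ satisfies
\begin{equation}\label{comm}
i[P,f]=2a\nabla f\cdot D-i\dv(a\nabla f).
\end{equation}
In particular the velocity is $V_l:=i[P,x_l]=2(aD)_l-i(\dv a)_l$. As $R_\eta fR_\eta^{-1}=f+R_\eta[f,P]$,
\begin{equation}\label{conj}
\|R_\eta fR_\eta^{-1}\|\ls\|f\|_\infty+\eta^{-1}(\|\nabla f\|_\infty+\|\nabla^2f\|_\infty)\quad\text{for }\eta\le1 .
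\end{equation}

Fix $\chi\in C_0^\infty(\R^n)$ with $0\le\chi\le1$ and $\chi(\xi)=1$ for $c_0|\xi|^2\le4$.

\begin{lem}\label{ell}
One has $\|[P,\chi(D)]u\|\ls\delta\|Du\|$, and $\|D^\gamma(1-\chi(D))\Pi_1\|\ls\delta$ for $|\gamma|\le2$.
\end{lem}
\begin{proof}
The commutator equals $\sum_{j,k}\big((D_ja_{jk})\chi(D)+[a_{jk},D_j\chi(D)]\big)D_k$, so Schur's test gives the first claim. On the range of $Z=(1-\chi(D))\Pi_1$ the form of $P$ is $\ge4$, whereas $\|ZP\|\le2\|Z\|$. Hence $4\|Z\|\le\|PZ\|\le2\|Z\|+C\delta$, and $\|Z\|+\|PZ\|\ls\delta$.
\end{proof}

\subsection{The Trace per Unit Volume}
The mean of a periodic function is written $\av f$. For operators commuting with the lattice translations, $\tau$ denotes the trace per unit volume, and
\[
\|A\|_2^2=\tau(A^*A)=\Big\langle\int|A(x,y)|^2\,dy\Big\rangle .
\]
These obey the usual rules for traces and Hilbert--Schmidt norms. In addition, the kernels show that
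\begin{equation}\label{parts}
\tau([x_l,A]B)=-\tau(A[x_l,B])
\end{equation}
when $A$, $B$ and the two commutators have finite $2$-norms.

Nash's heat kernel bound, which holds for $P$ and for the Dirichlet and Neumann problems on Lipschitz domains \cite[Ch.~2--3]{Da}, gives
\begin{equation}\label{nash}
1_{[0,2]}(P)(x,x)\ls1,\qquad 1_{[0,2]}(P_\Omega)(x,x)\ls1 .
\end{equation}
In particular $\|\Pi_1\|_2\ls1$.

A \emph{symbol} $\sigma(x,\xi)$ will be measurable and periodic in $x$, smooth in $\xi$ with bounded derivatives, and zero for $\xi$ outside a fixed ball. For its standard quantization $A=\OP(\sigma)$ one has $[x_l,A]=\OP(i\partial_{\xi_l}\sigma)$ and
\[
\|A\|_2^2=(2\pi)^{-n}\Big\langle\int|\sigma|^2d\xi\Big\rangle\ls\|A\|^2 .
\]
If $|\partial_\xi^\gamma\sigma|\le M$ for $|\gamma|\le n+1$, then
\begin{equation}\label{schur}
|A(x,y)|\ls M(1+|x-y|)^{-n-1},\qquad\|A\|\ls M .
\end{equation}

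\section{Estimates of the Density of States}\label{dos}
In this section it is assumed, for some $\eta_*\in[h,1]$ and a fixed constant $K$, that
\begin{equation}\label{I}
\|\Pi_\eta[P,D_l]\Pi_\eta\|_2\le K\eta^{3/2}\omega(1/\eta)\qquad\text{for }\eta_*\le\eta\le1,\ 1\le l\le n .
\end{equation}
Implied constants may depend on $K$, but not on $\eta_*$. The parameter $\eta$ ranges over $[\eta_*,1]$.

\begin{lem}\label{res}
For $R=R_\eta$ or $R=R_\eta^*$,
\[
\|[D_l,R]\Pi_1\|_2+\|[D_l,R](1-\Pi_1)\|\ls\eta^{-1/2}\omega(1/\eta).
\]
Hence $[D_l,R]X$ and $X[D_l,R]$ have $2$-norms $\ls\eta^{-1/2}\omega(1/\eta)(\|X\|+\|X\|_2)$.
\end{lem}
\begin{proof}
Here $[D_l,R]=R[P,D_l]R$ and $[P,D_l]=iD\cdot(\partial_la)D$. Since $\|DR\|\ls1/\eta$ and $\|DR(1-\Pi_1)\|\ls1$, the parts with $1-\Pi_1$ on either side are $O(\delta/\eta)$. This is acceptable, as $\delta/\eta\le\eta^{-1/2}\omega(1/\eta)$.

In the remaining part, sort by the larger of the two spectral parameters. Summation over dyadic $t\in[\eta,1]$ gives
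\[
\|\Pi_1[D_l,R]\Pi_1\|_2^2\ls\sum_t(\eta t)^{-2}t^3\omega(1/t)^2\ls\eta^{-1}\omega(1/\eta)^2.\qedhere
\]
\end{proof}

The density of states seen by $A$ is measured by
\[
\mu_A(\eta)=\Im\tau(AR_\eta A^*)=\eta\|AR_\eta\|_2^2 .
\]
Clearly $\|A\Pi_\eta\|_2^2\le2\eta\,\mu_A(\eta)$.

\begin{prop}\label{weg}
If $A=\OP(\sigma)$ and $\eta\le\eta_0\le1$, then
\[
\mu_A(\eta)\ls\mu_A(\eta_0)+\eta_0\Lambda^2+\omega(1/\eta)^2\|A\|^2,\qquad
\Lambda^2:=\Big\langle\int(|\sigma|^2+|\nabla_\xi\sigma|^2)\,d\xi\Big\rangle .
\]
\end{prop}
\begin{proof}
Let $Y=\sup_{[\eta,\eta_0]}\mu_A+\eta_0\Lambda^2+\omega(1/\eta)^2\|A\|^2$, and let $R=R_t$ for $\eta\le t\le\eta_0$. By ellipticity and Lemma~\ref{res}, each of $AR$, $RA^*$, $ARD_l$, $AD_lR$ and $V_lRA^*$ has $2$-norm $\ls(Y/t)^{1/2}$.

From $i[x_l,R]=RV_lR$ and $\sum D_lV_l=2P-iD\cdot\dv a$ it follows that
\[
2(1+it)R^2=\sum_l\big(iD_l[x_l,R]-[D_l,R]V_lR\big)-2R+iR(D\cdot\dv a)R .
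\]
Apply $\tau(A\,\cdot\,A^*)$. In the first term, \eqref{parts} moves the commutator onto $AD_l$ and $A^*$, where it has $2$-norm $\ls\Lambda$. Since $\partial_tR=iR^2$, this yields
\[
|\mu_A'(t)|\ls\Lambda(Y/t)^{1/2}+\|A\|\,\omega(1/t)\,Y^{1/2}/t+\delta Y/t .
\]
Integration gives
\[
\sup_{[\eta,\eta_0]}\mu_A\le\mu_A(\eta_0)+C\big(\eta_0^{1/2}\Lambda+\omega(1/\eta)\|A\|\big)Y^{1/2}+C\delta\log(1/h)\,Y .
\]
For small $h$ the supremum on the right can be absorbed.
\end{proof}

\begin{cor}\label{mult}
For bounded periodic $f$ and $|\gamma|\le2$,
\[
\|\Pi_\eta\|_2^2\ls\eta,\qquad
\|fD^\gamma\Pi_\eta\|_2^2+\eta^2\|fR_\eta\Pi_1\|_2^2\ls\eta\big(\av{|f|^2}+\omega(1/\eta)^2\|f\|_\infty^2\big).
\]
\end{cor}
\begin{proof}
Take $\eta_0=1$, first with $A=\chi(D)$ and then with $A=fD^\gamma\chi(D)$. The factor $\chi(D)$ is removed by Lemma~\ref{ell}. The resolvent is estimated by a dyadic sum.
\end{proof}

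For general symbols a pointwise estimate brings in the quadratic mean over the energy surfaces,
\[
[\sigma]^2:=\sup_{1/2\le E\le3/2}\Big\langle\int_{\Sp}|\sigma(x,\sqrt E\,a(x)^{-1/2}\theta)|^2\,d\theta\Big\rangle .
\]

\begin{cor}\label{micro}
If $|\sigma|+|\nabla_\xi\sigma|\le f(x)$ and $\eta\le\eta_0\le1$, then
\[
\mu_A(\eta)\ls[\sigma]^2+(\eta_0+\delta\eta_0^{-3})\av{f^2}+\omega(1/\eta)^2\|A\|^2 .
\]
\end{cor}
\begin{proof}
Write $Au(x)=(u\,|\,k_x)$ with $\hat k_x(\xi)=e^{-ix\cdot\xi}\overline{\sigma(x,\xi)}$. Then $\mu_A(\eta_0)=\av{\Im(Rk_x|k_x)}$ for $R=R_{\eta_0}$. Let $R^x$ be the corresponding resolvent for the constant matrix $a(x)$. The resolvent identity and Plancherel's formula give
\[
|((R-R^x)k_x|k_x)|\ls\|DR^*k_x\|\cdot\delta\,\big\||\cdot-x|DR^xk_x\big\|\ls\delta\eta_0^{-3}f(x)^2 .
\]
Moreover,
\[
\av{\Im(R^xk_x|k_x)}=(2\pi)^{-n}\Big\langle\int\frac{\eta_0|\sigma|^2\,d\xi}{(p-1)^2+\eta_0^2}\Big\rangle\ls[\sigma]^2+\eta_0\av{f^2}.
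\]
Now Proposition~\ref{weg} applies.
\end{proof}

\section{Dyadic Decomposition of the Commutator}\label{dyad}
\subsection{Splitting along the Resonance Set}
Fix a compact corona $\mathcal C\subset\R^n\setminus\{0\}$ and $m\in C_0^\infty(\R^n)$. The next result improves the trivial bound $\eta^{1/2}$.

\begin{prop}\label{key}
Assume \eqref{I}. Let $r\ge1$, $\varrho=hr$ and $\eta\in[\eta_*,1]$ satisfy $\varrho\le(h/\eta)^{20/17}$. If $W$ is periodic, $|W|\le1$ and $\supp\widehat W\subset r^{-1}\mathcal C$, then
\[
\|\Pi_\eta Wm(D)\Pi_\eta\|_2\ls\varrho^{1-\alpha_n}\eta^{1/2}.
\]
\end{prop}
\begin{proof}
Put $M=\varrho^{-1/20}$ and $\kappa=M^{-1/(2n+7)}$. Then
\[
\eta r\le M^{-3},\qquad\omega(r)=M^{-15},\qquad\delta\le M^{-18},\qquad\kappa^{1/12}=\varrho^{1-\alpha_n}.
\]

$1^\circ$ \emph{The splitting.} For a constant matrix $b$ with $c_0\le b\le c_0^{-1}$, let $\Phi_b(k,\xi)=2b\xi\cdot k+bk\cdot k$. Take $\phi\in C_0^\infty(\R)$ equal to $1$ near $0$, put $\phi_1(t)=(1-\phi(t))/(it)$, and define
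\[
\sigma_b=m(\xi)\,\phi\big(\tfrac r\kappa\Phi_b(D_x,\xi)\big)W,\qquad
s_b=\tfrac r\kappa\,m(\xi)\,\phi_1\big(\tfrac r\kappa\Phi_b(D_x,\xi)\big)W .
\]
By construction
\begin{equation}\label{cohom}
2b\xi\cdot\nabla_xs_b-i\dv_x(b\nabla_xs_b)=Wm-\sigma_b .
\end{equation}

A smooth cut-off in $rk$, equal to $1$ on $\mathcal C$ and supported in a larger corona, may be inserted in both multipliers. As functions of $(rk,\xi,b)$ they then lose at most a factor $\kappa^{-1}$ per derivative. Using $n+2$ derivatives in $k$, their convolution kernels are seen to be bounded by
\begin{equation}\label{kern}
CMr^{-n}(1+|z|/r)^{-n-2},
\end{equation}
respectively by $r$ times this. In the same way,
\begin{equation}\label{symb}
|\partial_x^\beta\partial_\xi^\gamma\partial_b^\iota\sigma_b|+r^{-1}|\partial_x^\beta\partial_\xi^\gamma\partial_b^\iota s_b|\ls Mr^{-|\beta|}
\quad\text{for }|\beta|,|\iota|\le2,\ |\gamma|\le n+2 .
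\end{equation}

Now let $b(x)$ be a mollification of $a$ at the scale $r$, with a non-negative kernel. Then $|a-b|+r|\nabla b|+r^2|\nabla^2b|\ls\omega(r)$. Insertion of $b=b(x)$ gives symbols $\sigma$ and $s$; put $A=\OP(\sigma)$ and $S=\OP(s)$. By Fourier inversion in $\xi$,
\[
S=\int f_y\,e^{iy\cdot D}\,dy,\qquad|\partial_x^\beta f_y|\ls Mr^{1-|\beta|}(1+|y|)^{-n-2}\quad\text{for }|\beta|\le2 .
\]
By \eqref{comm}, the operator $\int i[P,f_y]e^{iy\cdot D}dy$ has the symbol $2a\xi\cdot\nabla_xs-i\dv_x(a\nabla_xs)$. This differs from \eqref{cohom} by $O(M\omega(r))$, together with $n+1$ derivatives in $\xi$. So \eqref{schur} gives
\begin{equation}\label{split}
Wm(D)=A+i[P,S]-\int f_y\,i[P,e^{iy\cdot D}]\,dy+\mathcal E,\qquad\|\mathcal E\|\ls M\omega(r).
\end{equation}

$2^\circ$ \emph{The resonant part.} Divide $\R^n$ into cubes $Q$ of side $\ell=M^2r$. On each $Q$ both $a$ and $b$ are within $O(\omega(\ell))$ of a constant matrix $b_Q$, and $M\omega(\ell)\le M^{-1}$. By \eqref{symb}, they may therefore be replaced by $b_Q$ at the cost of $O(M^{-1})$ in $\|A\|$ and in $[\sigma]$.

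For constant $b$, and $P_b=D\cdot bD$, one has
\[
\OP(\sigma_b)=\frac1{2\pi}\int\hat\phi(t)\,e^{itrP_b/\kappa}\,Wm(D)\,e^{-itrP_b/\kappa}\,dt .
\]
Hence $\|\OP(\sigma_b)\|\ls1$, and so $\sum_Q1_Q\OP(\sigma_{b_Q})1_{3Q}$ has norm $\ls1$. The omitted part of the kernel has $|x-y|\ge\ell$ and contributes $O(M/\ell)$ by \eqref{schur}. Thus $\|A\|\ls1$.

Next write $\sigma_{b_Q}(\cdot,\xi)=q_\xi(D)W$, with the corona cut-off included in $q_\xi$. Take $\zeta\in C_0^\infty(2Q)$ with $\zeta=1$ on $Q$ and $|\nabla\zeta|\ls1/\ell$. By \eqref{kern},
\[
\|[\zeta,q_\xi(D)]W\|\ls(Mr/\ell)\,\ell^{n/2}=M^{-1}\ell^{n/2}.
\]
For fixed $k$ and $\xi=\sqrt E\,b_Q^{-1/2}\theta$, the bounded function $q_\xi(k)$ vanishes unless $\theta$ lies in a slab of width $O(\kappa)$. As $n\ge2$, such a slab meets $\Sp$ in a set of measure $O(\kappa^{1/2})$. Plancherel's formula gives $\int\|q_\xi(D)(\zeta W)\|^2d\theta\ls\kappa^{1/2}\ell^n$. Altogether $[\sigma]^2\ls\kappa^{1/2}$.

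Corollary~\ref{micro} is now used with $\eta_0=M^{-3}$ at the scale $\eta'=\max(\eta,h\kappa^{-1/3})\le\eta_0$. Since $\omega(1/\eta')^2\le\kappa^{1/2}$, it gives $\mu_A(\eta')\ls\kappa^{1/2}$. Because $h\le\eta$,
\[
\|A\Pi_\eta\|_2^2\le\|A\Pi_{\eta'}\|_2^2\ls\eta'\kappa^{1/2}\le\eta\kappa^{1/6}.
\]

$3^\circ$ \emph{The other terms.} As $\|S\|\ls Mr$ and $\|\Pi_\eta\|_2\ls\eta^{1/2}$,
\[
\|\Pi_\eta(i[H,S]+\mathcal E)\Pi_\eta\|_2\ls(\eta Mr+M\omega(r))\eta^{1/2}\ls M^{-2}\eta^{1/2}.
\]
For the integral in \eqref{split}, let $R=R_{1/r}$; note that $\eta\le1/r\le1$. Then $\|R^{-1}\Pi_\eta\|\ls1/r$ and
\[
Rf_y[P,e^{iy\cdot D}]R=(Rf_yR^{-1})[e^{iy\cdot D},R].
\]
Duhamel's formula and Lemma~\ref{res}, with $X=e^{ity\cdot D}\Pi_1$, give $\|[e^{iy\cdot D},R]\Pi_1\|_2\ls|y|r^{1/2}\omega(r)$. In view of \eqref{conj}, the integral therefore contributes at most a constant times
\[
r^{-2}\cdot Mr\cdot r^{1/2}\omega(r)=M\varrho^{1/4}h^{1/2}\le M^{-4}\eta^{1/2}.
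\]
All contributions are $O(\kappa^{1/12}\eta^{1/2})$.
\end{proof}

\subsection{Induction on Scales}
\begin{thm}\label{mom}
Under \eqref{hyp}, the estimate \eqref{I} holds with $\eta_*=h$ and with $K$ independent of $h$. Hence Section~\ref{dos} applies for all $\eta\in[h,1]$.
\end{thm}
\begin{proof}
Assume first that \eqref{I} holds with $K=2$ for some $\eta_*$, and let $\eta=\eta_*$. Make a Littlewood--Paley decomposition
\[
a=\av a+a_\infty+\sum_{r=1,2,4,\dots}a_r ,
\]
in which $\supp\hat a_r\subset r^{-1}\mathcal C$ and $\supp\hat a_\infty$ is disjoint from $\supp\chi-\supp\chi$. By \eqref{hyp}, $|\nabla a_r|\ls h\varrho^{\alpha-1}$ with $\varrho=hr$, and $|\nabla a_\infty|\ls\delta$.

Insert this in $\Pi_\eta D\cdot(\partial_la)D\,\Pi_\eta$. The supports imply $\chi(D)(\partial_la_\infty)\chi(D)=0$. So by Lemma~\ref{ell}, $a_\infty$ contributes $O(\delta^2\eta^{1/2})$ to the $2$-norm. At the same cost a factor $\chi(D)$ may be inserted on the right in the sum of the other terms.

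Now $D\cdot(\partial_la_r)D\chi(D)$ is $O(h\varrho^{\alpha-1})$ times a finite sum of operators $Wm(D)$ as in Proposition~\ref{key}. That result is used for $\varrho\le\varrho_0:=(h/\eta)^{20/17}$, and the trivial bound otherwise. Since $\alpha>\alpha_n$,
\begin{equation}\label{gain}
\begin{split}
\|\Pi_\eta[P,D_l]\Pi_\eta\|_2&\ls\eta^{1/2}\Big(\delta^2+h\sum_{\varrho\le\varrho_0}\varrho^{\alpha-\alpha_n}+h\sum_{\varrho>\varrho_0}\varrho^{\alpha-1}\Big)\\
&\ls\eta^{1/2}h\,(\eta/h)^{1/5}=(h/\eta)^{1/20}\eta^{3/2}\omega(1/\eta).
\end{split}
\end{equation}

Consequently there is a fixed $C_*$ such that, if $\eta_*\ge C_*h$, the inequality in \eqref{I} holds at $\eta=\eta_*$ with constant $1$. Its left-hand side increases with $\eta$, and its right-hand side is proportional to $\eta^{3/4}$. So \eqref{I} holds with $K=2$ down to $\eta_*/2$.

The induction starts at $\eta_*=1$, where the left-hand side is $O(\delta)$, and it reaches $C_*h$. The range $[h,C_*h]$ is covered by monotonicity, with a larger $K$.
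\end{proof}

\section{The Weyl Law for Periodic Operators}\label{sum}
In this section $\psi$ is a smooth periodic function with
\begin{equation}\label{psi}
0\le\psi\le1,\qquad|\nabla\psi|\ls1,\qquad\av{|\nabla\psi|}\ls h .
\end{equation}

\subsection{Almost Conserved Observables}
For first order differential operators introduce the seminorm
\[
|Q|_\eta=\eta^{-1/2}\|R_\eta[P,Q]\Pi_\eta\|_2 .
\]
Clearly $|Q|_\eta\le2\eta^{-1/2}\|Q\Pi_\eta\|_2$. Put $Q_l=\frac12(\psi D_l+D_l\psi)$.

\begin{lem}\label{obs}
For $h\le\eta\le1$ one has $|D_l|_\eta+|V_l|_\eta\ls(h/\eta)^{3/4}$ and $|Q_l|_\eta\ls(h/\eta)^{1/2}$.
\end{lem}
\begin{proof}
For $D_l$ this follows from Lemma~\ref{res}. The terms of order $0$ in $V_l$ and $Q_l$ are covered by Corollary~\ref{mult}. It remains to treat $fD_j$ when $f$ is $\psi$ or an entry of $a$.

Let $\tilde f$ be $f$ mollified at the scale $1/\eta$. By \eqref{conj},
\[
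|fD_j|_\eta\ls\eta^{-1/2}\|(f-\tilde f)D_j\Pi_\eta\|_2+\eta^{-3/2}\|[P,\tilde f]D_j\Pi_\eta\|_2+|D_j|_\eta .
\]
Let $q$ denote $f-\tilde f$ or a coefficient of $\eta^{-1}[P,\tilde f]$. For an entry of $a$ one has $|q|\ls\omega(1/\eta)$. For $f=\psi$ one has $|q|\ls1$ and $\av{|q|}\ls h/\eta$. In both cases Corollary~\ref{mult} gives the claim.
\end{proof}

\subsection{The Sum Rule}
\begin{prop}\label{rule}
Let $h\le\eta\le1$. Suppose $g\in C^\infty([-1,\infty[)$ is real, vanishes for $|s|>\eta$ and fulfils $|g^{(j)}|\ls\eta^{1-j}$ for $j\le3$. Then $F(s)=ng(s)+2(1+s)g'(s)$ satisfies
\[
|\tau(\psi F(H))|\ls h\,(h/\eta)^{1/4}.
\]
\end{prop}
\begin{proof}
In the Bloch decomposition \cite[Sect.~XIII.16]{RS}, the operators act on periodic functions with $D$ replaced by $D+\vartheta$. Let $s_j$ and $u_j$ be the eigenvalues and orthonormal eigenfunctions of $H(\vartheta)$. The sign $\sum'$ will mean summation, followed by averaging over $\vartheta$ and division by the cell volume. Thus $\tau(A)=\sum'A_{jj}$.

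One has $\partial_{\vartheta_l}H=V_l$ and $\partial_{\vartheta_l}Q_l=\psi$. The function $\Tr(Q_l(\vartheta)g(H(\vartheta)))$ is smooth and periodic in $\vartheta$, so its derivative has mean $0$. By first order perturbation theory this means
\[
n\tau(\psi g(H))+\sideset{}{'}\sum_{l,j,k}\frac{g(s_j)-g(s_k)}{s_j-s_k}(V_l)_{jk}(Q_l)_{kj}=0,
\]
with the quotient read as $g'(s_j)$ for $s_j=s_k$.

The quotient differs from $\frac12(g'(s_j)+g'(s_k))$ by $O(\min(1,|s_j-s_k|^2/\eta^2))$, and both vanish unless $|s_j|\le\eta$ or $|s_k|\le\eta$. For $|s_j|\le\eta$,
\begin{equation}\label{min}
\min(1,|s_j-s_k|/\eta)\ls|s_j-s_k|/|s_k-i\eta| .
\end{equation}
So the Cauchy--Schwarz inequality gives
\begin{equation}\label{trap}
\Big|n\tau(\psi g(H))+\sideset{}{'}\sum_{l,j}g'(s_j)\Re(V_lu_j|Q_lu_j)\Big|\ls\eta\sum_l|V_l|_\eta|Q_l|_\eta\ls\eta\,(h/\eta)^{5/4}.
\end{equation}

With $f=\psi\dv a-a\nabla\psi$, an integration by parts over the cell shows that
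\[
\sum_l\Re(V_lu|Q_lu)=2\Re(Pu|\psi u)+\tfrac12\int f\cdot\nabla|u|^2\,dx+\tfrac12\int|u|^2\dv a\cdot\nabla\psi\,dx .
\]
In \eqref{trap} the first term produces $2\tau(\psi Pg'(H))$. The second produces $\frac i2\sum_l\tau(f_l[D_l,g'(H)])$, which by \eqref{min} is
\[
\ls\sum_l\|f_l\Pi_\eta\|_2\,\eta^{1/2}|D_l|_\eta .
\]
The third is $\ls\delta\,\||\nabla\psi|\Pi_\eta\|_2\|\Pi_\eta\|_2$. As $\av{|f|^2}+\av{|\nabla\psi|^2}\ls h$, both of these are $O(\eta(h/\eta)^{5/4})$ by Corollary~\ref{mult}.
\end{proof}

\begin{thm}\label{per}
Under \eqref{hyp} and \eqref{psi}, $\ \tau(\psi1_{[0,1]}(P))=c_n\av{\psi(\det a)^{-1/2}}+O(h)$.
\end{thm}
\begin{proof}
Take a smooth decreasing $\Theta$ with $\Theta(t)+\Theta(-t)=1$ and $\Theta(t)=0$ for $t\ge1/4$. For $\eta\le1$ put $G_\eta(E)=\Theta((E^{n/2}-1)/\eta)$. Then $G_\eta=1_{[0,1]}$ for $|E-1|\ge\eta/4$, and $\int_0^\infty G_\eta E^{n/2-1}dE=2/n$.

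Hence $F(s)=(G_\eta-G_{\eta/2})(1+s)$ has the form in Proposition~\ref{rule}, with
\[
g(s)=\tfrac12(1+s)^{-n/2}\int_{-1}^sF(t)(1+t)^{n/2-1}\,dt .
\]
Summation over dyadic $\eta\in[h,1]$, and the bound $\tau(\Pi_h)\ls h$, give
\[
\tau(\psi1_{[0,1]}(P))=\tau(\psi G_1(P))+O(h).
\]

For $t\ge1$ the dilates $a(\cdot/t)$ and $\psi(\cdot/t)$ satisfy \eqref{hyp} and \eqref{psi} with $h/t$ in place of $h$. Applied to them with $\eta=1$ and $g(s)=G_1(1+s)$, Proposition~\ref{rule} yields
\[
\frac d{dt}\big(t^{-n}\tau(\psi G_1(P/t^2))\big)=O(h/t^2).
\]
Since $a$ is smooth, the leading term of the semiclassical functional calculus shows that the expression in parentheses tends to
\[
(2\pi)^{-n}\Big\langle\psi\int G_1(p)\,d\xi\Big\rangle=c_n\av{\psi(\det a)^{-1/2}}\quad\text{for }t\to\infty .
\]
Integration over $[1,\infty[$ completes the proof.
\end{proof}

\section{Lipschitz Boundaries}\label{bdry}
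Recall that $\Omega$ now denotes the dilated domain, lying in a cell of volume $\approx h^{-n}$. Apply Theorem~\ref{per} with $\psi$ as the periodic extension of $1_\Omega$, mollified at the scale $1$. In view of \eqref{nash}, Theorem~\ref{main} is then reduced to the following comparison.

\begin{thm}\label{comp}
$\Tr1_{[0,1]}(P_\Omega)-\Tr(1_\Omega1_{[0,1]}(P)1_\Omega)=O(h^{1-n})$.
\end{thm}

The proof occupies this section. Here $\|\cdot\|_\HS$ is the ordinary Hilbert--Schmidt norm.

\subsection{Decomposition of Phase Space}
Let $\mathrm d(x)=\min(\dist(x,\partial\Omega),c_1/h)$ for a small constant $c_1$. For dyadic $d\in[d_0,c_1/h]$, with $d_0$ a large constant, put $\Omega_d=\{x\in\Omega\mid d\le\mathrm d(x)\le8d\}$. Then $|\Omega_d|\ls v_d:=dh^{1-n}$. Set
\[
M=M_d=\min(d,(hd)^{-1})^{1/(100n)},\qquad w=\frac d{8M},\qquad\kappa=M^{-6}.
\]
As $\sum_dM_d^{-1}\ls1$, an error $O(h^{1-n}/M)$ from each $d$ is acceptable. Note that $w\ge M^{13}$, $Md\le1/h$ and
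\begin{equation}\label{small}
h^{-n}\omega(1/\eta)^2\le M^{-49n}v_d\quad\text{for }\eta\ge1/(Md).
\end{equation}

Choose real $\psi_\nu\in C_0^\infty(\Omega)$ with boundedly overlapping supports and $\sum\psi_\nu^2\le1$, with equality where $\mathrm d(x)\ge8d_0$. This can be done so that each $\nu$ belongs to one $d$, with
\[
\supp\psi_\nu\subset\Omega_d\cap B(x_\nu,w),\qquad x_\nu\in\Omega_d,\qquad|\partial^\gamma\psi_\nu|\ls w^{-|\gamma|},
\]
and so that $O(v_d/w^n)$ indices belong to each $d$. By \eqref{nash}, the function $1-\sum\psi_\nu^2$ contributes $O(h^{1-n})$ to both traces.

High frequencies are negligible too. Indeed, let $E=1_{[0,1]}(P_\Omega)$ and $Z=(1-\chi(D))\psi_\nu E$. Then
\[
PZ=ZP_\Omega+(1-\chi(D))[P,\psi_\nu]E-[P,\chi(D)]\psi_\nu E .
\]
Here $\|PZ\|_\HS\ge4\|Z\|_\HS$ and $\|ZP_\Omega\|_\HS\le\|Z\|_\HS$. So Lemma~\ref{ell}, Caccioppoli's inequality and \eqref{nash} give $\|Z\|_\HS^2\ls(w^{-2}+\delta^2)w^n$. The sum over all $\nu$ is $O(h^{1-n})$. The same holds with $P$ in place of $P_\Omega$.

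Cover $\supp\chi$ by cubes from a grid of side $\kappa$, with centres $\xi_j$ and indicator functions $1_j$. For each \emph{packet} $B=\psi_\nu1_j(D)$ put
\[
\Delta_B=\Tr B^*1_{[0,1]}(P_\Omega)B-\Tr B^*1_{[0,1]}(P)B .
\]
It remains to show that $\sum_B|\Delta_B|\ls h^{1-n}$.

Write the velocity of $B$ as $v=2a(x_\nu)\xi_j=|v|\theta_B$ with $\theta_B\in\Sp$. Its \emph{free path} $L=L_B$ is the largest dyadic number in $[d/2,Md]$ for which the closed $3w$-neighbourhood of at least one of the segments $[x_\nu,x_\nu\pm L\theta_B]$ lies in $\Omega$.

\subsection{Comparison of Resolvents}
For a packet $B$ and $\eta>0$, let $R=R_\eta$, $R_\Omega=(P_\Omega-1-i\eta)^{-1}$ and
\begin{gather*}
m=\Tr B^*RB,\qquad m_\Omega=\Tr B^*R_\Omega B,\qquad U=\|RB\|_\HS+\|B\|_\HS,\\
e=\|(2aD-v)RB\|_\HS+\|(2aD-v)R^*B\|_\HS+U/w .
\end{gather*}

\begin{lem}\label{tube}
One has
\[
|m_\Omega-m|\ls\begin{cases}
U^2/(\eta L^2)+\eta(M^4Ue+M^8e^2)&\text{for }1/L\le\eta\le1/w,\\
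U^2/(\eta d^2)&\text{for }1/w\le\eta\le1,\\
\|B\|_\HS^2\,\eta^{-3/2}d^{-2}&\text{for }\eta\ge1.
\end{cases}
\]
\end{lem}
\begin{proof}
Assume that the free segment has direction $+\theta_B$. Otherwise replace $R$ and $R_\Omega$ by their adjoints, which conjugates $m_\Omega-m$ and changes the sign of the right-hand side of \eqref{flux} below.

Let $f$ be in the range of $B$ and put $u=Rf$. Let $\varphi\ge0$ be bounded, Lipschitz and zero on $B(x_\nu,w)$. The imaginary and real parts of $((H-i\eta)u\,|\,\varphi^2u)=0$ give
\begin{gather}
\eta\|\varphi u\|^2=\Re\int\varphi\,\bar u\,\nabla\varphi\cdot2aDu\,dx,\label{flux}\\
\|\varphi Du\|\ls\|\varphi u\|+\|\nabla\varphi\|_\infty\|u\| .\label{cacc}
\end{gather}
Thus $\|\varphi u\|\ls\eta^{-1}\|\nabla\varphi\|_\infty\|Du\|$. If $v\cdot\nabla\varphi\le0$, then $Du$ may here be replaced by $(2aD-v)u$.

Let $\rho(x)$ be the distance from $x$ to the ray $x_\nu+\R_+\theta_B$; it is non-increasing in the direction $\theta_B$. Take $\varphi_1=\min(1,(\rho/w-1)_+)$ and $\varphi_2=\min(1,(4|x-x_\nu|/L-1)_+)$. For $T=RB$ and $T=DRB$ it follows that
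\[
\|\varphi_1T\|_\HS\ls\frac e{\eta w}\quad\text{if }\eta\le1/w,\qquad
\|\varphi_2T\|_\HS\ls\frac U{\eta L}\quad\text{for all }\eta>0 .
\]

Let $\zeta=\zeta_1\zeta_2$, where $\zeta_1$ decreases linearly from $1$ to $0$ for $2w\le\rho\le3w$, and $\zeta_2$ does so for $L/2\le|x-x_\nu|\le L$. Then $\supp\zeta\subset\Omega$, $\zeta f=f$ and $|\nabla\zeta|\ls\varphi_1/w+\varphi_2/L$. Put $u'=R_\Omega^*f$. Testing the equations for $u$ and $u'$ with $\zeta u'$ and $\zeta u$ gives
\[
((R_\Omega-R)f|f)=\int a\nabla\zeta\cdot(\bar u'\nabla u-u\nabla\bar u')\,dx .
\]
Therefore $|m_\Omega-m|\ls U'Y$, where
\[
U'=\|R_\Omega^*B\|_\HS+\|DR_\Omega^*B\|_\HS,\qquad Y=\frac U{\eta L^2}+\frac e{\eta w^2}.
\]

For $\eta\le1$ one has $U'^2\ls\eta^{-1}\Im m_\Omega+\|B\|_\HS^2\ls U^2+U'Y/\eta$. Hence $|m_\Omega-m|\ls UY+Y^2/\eta$. This gives the first case, in which $\eta L\ge1$ and $\eta w\ge M^{-2}/8$.

In the other two cases omit $\zeta_1$ and replace $L$ by $d/2$, so that $Y\approx U/(\eta d^2)$. For $\eta\ge1$ use also $U\ls\|B\|_\HS$ and $U'\ls\eta^{-1/2}\|B\|_\HS$.
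\end{proof}

\subsection{Summation over Packets}
For $2L\le Md$, let $Z_{d,L}$ be the set of $(x,\theta)\in\Omega_d\times\Sp$ for which \emph{both} segments $[x,x\pm2L\theta]$ come within $Cw$ of $\partial\Omega$; here $C$ is a large constant. For the one remaining value of $L$, put $Z_{d,L}=\Omega_d\times\Sp$.

\begin{lem}\label{sums}
For $1/(Md)\le\eta\le1$, the sums over the packets belonging to $d$ fulfil $\sum\|B\|_\HS^2\ls v_d$ and $\eta\sum U^2\ls v_d$. If moreover $\eta\le1/w$, then
\[
\eta\sum e^2\ls M^{-12}v_d,\qquad\eta\sum_{L_B=L}U^2\ls|Z_{d,L}|+v_d/M .
\]
\end{lem}
\begin{proof}
The first bound is clear. In the second, insert $1=\Pi_1+(1-\Pi_1)$ to the left of $B$. As $R(1-\Pi_1)$ is bounded, Corollary~\ref{mult} and \eqref{small} give
\[
\sum\|RB\|_\HS^2\ls\|R\Pi_11_{\Omega_d}\|_\HS^2+v_d\ls v_d/\eta .
\]

To estimate $e$, write, for $R$ as well as for $R^*$,
\[
(2aD-v)RB=2a\big([D,R]B+R(D\psi_\nu)1_j(D)+RB(D-\xi_j)\big)+2(a-a(x_\nu))\xi_jRB .
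\]
The same insertion and Lemma~\ref{res} show that the first three terms contribute $O(h^{-n}\omega(1/\eta)^2)$, $O(v_d/w^2)$ and $O(\kappa^2v_d)$ to $\eta\sum e^2$. In the last term,
\[
|a-a(x_\nu)|\ls\omega(1/\eta)(1+\eta\varphi)\quad\text{for }\varphi=(|x-x_\nu|-w)_+ .
\]
So \eqref{flux}, applied to truncations of $\varphi$, bounds its norm by $C\omega(1/\eta)U$. By \eqref{small} all four contributions are $O(M^{-12}v_d)$.

For the final claim, let $F_\nu$ be the union of the cubes for which $\psi_\nu1_j(D)$ has free path $L$. Take $0\le\chi_\nu\le1$ equal to $1$ on the $\kappa$-neighbourhood of $F_\nu$, supported in its $3\kappa$-neighbourhood, and with $|\partial^\gamma\chi_\nu|\ls\kappa^{-|\gamma|}$. Since $\kappa w\ge d^{1/2}$, the decay of $\hat\psi_\nu$ gives
\[
\|1_{F_\nu}(D)\psi_\nu(1-\chi_\nu(D))\|_\HS^2\ls w^nd^{-3}.
\]
As $\|R\|\le1/\eta\le Md$, it follows that
\[
\eta\sum_{L_B=L}U^2\ls\eta\sum_\nu\|\psi_\nu\chi_\nu(D)R\|_\HS^2+v_d/M .
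\]
By averaging over signs, the first term on the right is $\ls h^{-n}\mu_A(\eta)$ for some $A=\OP(\sigma)$, where $\sigma$ is the periodic extension of $\sum\pm\psi_\nu(x)\chi_\nu(\xi)$.

Apply Corollary~\ref{micro} with $f=C\kappa^{-1}1_{\Omega_d}$ and $\eta_0=M^{-13}$. Since $\|A\|\ls\kappa^{-n-1}$, it yields in view of \eqref{small} that
\[
h^{-n}\mu_A(\eta)\ls h^{-n}[\sigma]^2+v_d/M .
\]
Suppose $\sigma(x,\xi)\ne0$ and $p(x,\xi)\ge1/2$. Then some packet with free path $L$ has $|x-x_\nu|\le w$ and $|2a(x)\xi-v|\ls\kappa+\omega(w)\ls\kappa$. As $L\kappa\ls w$, the maximality of $L$ implies $(x,a\xi/|a\xi|)\in Z_{d,L}$. Hence $h^{-n}[\sigma]^2\ls|Z_{d,L}|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{comp}]
By Lemma~\ref{taub},
\[
|\Delta_B|\ls\int_{1/L}^{2/L}\Im m\,d\eta+\int_{1/L}^\infty|m_\Omega-m|\,d\eta .
\]
In the first integral $\Im m\le\eta U^2\le4U^2/(\eta L^2)$.

Now insert Lemmas~\ref{tube} and \ref{sums}. The terms $U^2/(\eta L^2)$ contribute $\ls\sum_L(|Z_{d,L}|+v_d/M)/L$. Those containing $e$ contribute $\ls M^{-2}v_d/w$, and the range $\eta\ge1/w$ contributes $\ls v_dw/d^2$. So for each $d$,
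\[
\sum|\Delta_B|\ls h^{1-n}/M+\sum_L|Z_{d,L}|/L .
\]

The largest $L$ gives $O(h^{1-n}/M)$. For the other values, consider first those $(x,\theta)\in Z_{d,L}$ for which one of the segments lies in $\Omega$. Since $hL\le c_1^{1/2}$, part $1^\circ$ of Lemma~\ref{chord} applies after dilation, and shows that they have measure $O(wh^{1-n})$. Their contribution is acceptable, for $\sum_Lw/L\ls1/M$.

For the remaining $(x,\theta)$ both segments meet $\partial\Omega$, so the chord through $x$ has length $\ell(x,\theta)\le4L$. The $\Omega_d$ overlap boundedly. By $2^\circ$ of Lemma~\ref{chord}, the sum over all $d$ and $L$ is therefore
\[
\ls\int_{\Sp}\int_\Omega\frac{dx\,d\theta}{\ell(x,\theta)}\ls h^{1-n}.
\]
This proves Theorem~\ref{comp}, and with it Theorem~\ref{main}.
\end{proof}

\section{Final Remarks}\label{final}
From now on the original, undilated variables are used.

\begin{proof}[Proof of Corollary~\ref{mfd}]
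One may assume $\alpha<1$. By a smooth triangulation and Dirichlet--Neumann bracketing, it suffices to treat a Euclidean simplex. There the form is $\int a\nabla u\cdot\nabla\bar u\,dx$ in $L_2(\rho\,dx)$, with $a,\rho\in C^\alpha$ and $\rho>0$.

Extend $\rho$ to a positive $C^\alpha$-function with mean $1$ on a large ball. By Dacorogna and Moser \cite[Thm.~1]{DM}, it is the Jacobian determinant of a $C^{1,\alpha}$-diffeomorphism of the closed ball. This change of variables turns $\rho\,dx$ into Lebesgue measure, keeps the coefficients in $C^\alpha$ and maps the simplex onto a Lipschitz domain. So Theorem~\ref{main} applies.
\end{proof}

A lacunary series shows that H\"older continuity alone does not suffice.

\begin{exmp}\label{ex}
Let $0<\alpha<1/3$. On $]0,\pi[^n$ take Dirichlet conditions and $a=\operatorname{diag}(1,1+q(x_1),1,\dots,1)$. Here $q=\sum\varepsilon_j\cos(k_jx_1)$ with $\varepsilon_j=k_j^{-\alpha}$, for rapidly increasing integers $k_j$ such that $\sum\varepsilon_j\le1/2$. Then $a\in C^\alpha$.

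Let $N_j$ and $W_j\lambda^n$ be the counting function and the Weyl term for the $j$th partial sum. Strict convexity of $(1+q)^{-1/2}$ gives $W_j\ge W_{j-1}+c\varepsilon_j^2$ when $k_j$ is large. After separation of variables only the modes $\sin(mx_2)$ with $m\le2\lambda$ matter, and for these
\[
\Big|\int\cos(k_jx_1)m^2|u|^2\,dx\Big|\le\frac{2m^2}{k_j}\|u\|\,\|\partial_1u\|\le\frac{2\lambda}{k_j}\|\nabla u\|^2 .
\]
So $N_j(\lambda)\le N_{j-1}(\lambda(1+C\varepsilon_j\lambda/k_j))$ for $\lambda\le\varepsilon_jk_j$.

Take $\lambda_j=c'\varepsilon_jk_j$ with $c'$ small. Then \eqref{weyl}, applied to $N_{j-1}$, gives
\[
W_j\lambda_j^n-N_j(\lambda_j)\ge(c''k_j^{1-3\alpha}-C_{j-1})\lambda_j^{n-1}.
\]
By min-max the later terms of $q$ are negligible if $k_{j+1}$ is large enough. Hence \eqref{weyl} fails for $a$.
\end{exmp}

The critical H\"older exponent for \eqref{weyl} thus lies in $[1/3,\alpha_n]$. Its value is left as an open problem.

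\appendix
\section{A Tauberian Lemma}
The following is a variant of Pleijel's inequality \cite{Pl}.

\begin{lem}\label{taub}
Let $\nu_1$, $\nu_2$ be positive measures on $\R$ with the same finite mass, and put $m_j(\eta)=\int(s-i\eta)^{-1}d\nu_j(s)$. Then for every $L>0$,
\[
|(\nu_1-\nu_2)(]-\infty,0])|\ls\int_{1/L}^{2/L}\Im m_1\,d\eta+\int_{1/L}^\infty|m_1-m_2|\,d\eta .
\]
\end{lem}
\begin{proof}
Expansion of $\arctan$ at $\pm\infty$ shows that, for $t>0$,
\[
\Big|1_{]-\infty,0]}(s)-\frac12+\frac1\pi\arctan\frac st+\frac1\pi\frac{ts}{s^2+t^2}\Big|\ls\frac{t^2}{s^2+t^2}.
\]
Here $\arctan(s/t)=\int_t^\infty\Re(s-i\eta)^{-1}d\eta$. Integration against $\nu_1-\nu_2$ bounds the left-hand side of the lemma by a constant times
\[
t\Im m_1(t)+t|m_1(t)-m_2(t)|+\int_t^\infty|m_1-m_2|\,d\eta .
\]
It remains to average over $t\in[1/L,2/L]$.
\end{proof}

\section{Chords of Lipschitz Domains}
Let $\ell(x,\theta)$ denote the length of the component of $\Omega\cap(x+\R\theta)$ that contains $x$.

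\begin{lem}\label{chord}
For a bounded Lipschitz domain $\Omega$ there are $c,C>0$ with the following properties.

$1^\circ$ If $|z|\le c$ and $w>0$, then the set of $x$ such that $[x,x+z]\subset\Omega$ and $\dist([x,x+z],\partial\Omega)\le w$ has measure at most $Cw$.

$2^\circ$ For every $\theta\in\Sp$ one has $\int_\Omega\ell(x,\theta)^{-1}dx\le\mathcal H^{n-1}(\partial\Omega)$.
\end{lem}
\begin{proof}
In $1^\circ$ one may assume $w\le c$. The segment then lies in one of finitely many cylinders in which $\Omega$ is given by $y_n>f(y')$, with $f$ Lipschitz. The minimum of $y_n-f(y')$ over the segment belongs to $]0,C'w]$. This minimum equals $x_n$ plus a function of $(x',z)$. So for fixed $x'$, the coordinate $x_n$ is confined to an interval of length $C'w$.

In $2^\circ$ the integral along a line parallel to $\theta$ equals the number of chords on it. This is at most the number of its points on $\partial\Omega$. The area formula for the projection of $\partial\Omega$ onto $\theta^\perp$ gives the claim.
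\end{proof}

\begin{thebibliography}{99}
\bibitem{Av} V.~G. Avakumovi\'c, \emph{\"Uber die Eigenfunktionen auf geschlossenen Riemannschen Mannigfaltigkeiten}, Math. Z. \textbf{65} (1956).
\bibitem{BI} M.~Bronstein and V.~Ivrii, \emph{Sharp spectral asymptotics for operators with irregular coefficients. I. Pushing the limits}, Comm. Partial Differential Equations \textbf{28} (2003).
\bibitem{Co} R.~Courant, \emph{\"Uber die Eigenwerte bei den Differentialgleichungen der mathematischen Physik}, Math. Z. \textbf{7} (1920).
\bibitem{DM} B.~Dacorogna and J.~Moser, \emph{On a partial differential equation involving the Jacobian determinant}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{7} (1990).
\bibitem{Da} E.~B. Davies, \emph{Heat kernels and spectral theory}, Cambridge University Press, 1989.
\bibitem{FL} R.~L. Frank and S.~Larson, \emph{Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains}, Invent. Math. (2025).
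\bibitem{GLPS} F.~Golse, P.-L. Lions, B.~Perthame and R.~Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. \textbf{76} (1988).
\bibitem{HS} E.~M. Harrell and J.~Stubbe, \emph{On trace identities and universal eigenvalue estimates for some partial differential operators}, Trans. Amer. Math. Soc. \textbf{349} (1997).
\bibitem{H68} L.~H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. \textbf{121} (1968).
\bibitem{H89} L.~H\"ormander, \emph{Continuity of pseudo-differential operators of type $1,1$}, Comm. Partial Differential Equations \textbf{14} (1989).
\bibitem{Iv00} V.~Ivrii, \emph{Sharp spectral asymptotics for operators with irregular coefficients}, Internat. Math. Res. Notices (2000).
\bibitem{Iv03} V.~Ivrii, \emph{Sharp spectral asymptotics for operators with irregular coefficients. II. Domains with boundaries and degenerations}, Comm. Partial Differential Equations \textbf{28} (2003).
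\bibitem{J} J.~Johnsen, \emph{Fundamental results for pseudo-differential operators of type $1,1$}, Axioms \textbf{5} (2016), no.~2, 13.
\bibitem{NS} Yu.~Netrusov and Yu.~Safarov, \emph{Weyl asymptotic formula for the Laplacian on domains with rough boundaries}, Comm. Math. Phys. \textbf{253} (2005).
\bibitem{Pl} \AA.~Pleijel, \emph{On a theorem by P.~Malliavin}, Israel J. Math. \textbf{1} (1963).
\bibitem{RS} M.~Reed and B.~Simon, \emph{Methods of modern mathematical physics IV}, Academic Press, 1978.
\bibitem{Se78} R.~Seeley, \emph{A sharp asymptotic remainder estimate for the eigenvalues of the Laplacian in a domain of $\R^3$}, Adv. Math. \textbf{29} (1978).
\bibitem{Se80} R.~Seeley, \emph{An estimate near the boundary for the spectral function of the Laplace operator}, Amer. J. Math. \textbf{102} (1980).
\bibitem{Sm} H.~F. Smith, \emph{Sharp $L^2$--$L^q$ bounds on spectral projectors for low regularity metrics}, Math. Res. Lett. \textbf{13} (2006).
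\bibitem{Zi98} L.~Zielinski, \emph{Asymptotic distribution of eigenvalues for some elliptic operators with intermediate remainder estimate}, Asymptot. Anal. \textbf{17} (1998).
\bibitem{Zi99} L.~Zielinski, \emph{Sharp spectral asymptotics and Weyl formula for elliptic operators with non-smooth coefficients}, Math. Phys. Anal. Geom. \textbf{2} (1999).
\end{thebibliography}
\end{document}
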